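\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[centering]{geometry}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\dist}{dist}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\hmf}{\mathcal H^f}
\newcommand{\hcf}{\mathcal H^f_\infty}
\newcommand{\cc}{\mathcal C_\omega}
\newcommand{\ck}{\mathcal K}
\newcommand{\cn}{\mathcal N}
\newcommand{\cg}{\mathcal G}
\newcommand{\fs}{\mathfrak S}
\newcommand{\cha}{\mathbf 1}
\newcommand{\bx}{\mathbf x}
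\newcommand{\bq}{\mathbf q}
\newcommand{\bp}{\mathbf p}
\newcommand{\bv}{\mathbf v}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Hausdorff measure and convex targets]{Hausdorff measure of limsup sets arising in Diophantine approximation with arbitrary convex targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Y.~He proved a zero-full law for the Hausdorff measure of weighted well approximable systems of linear forms. It applies to monotonic or univariable approximating functions and to a restricted class of dimension functions.

We prove a zero-full law that needs none of these assumptions. Moreover, the coordinate boxes of the weighted setup are replaced by arbitrary convex sets containing the origin, whose shape and orientation may change freely with the denominator. The criterion is an explicit series built from the volumes and the lattice widths of these sets.

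As an application, He's original series remains the correct one, without monotonicity, whenever hyperplanes have positive measure or the boxes are rotated away from rational and Liouville directions.
\end{abstract}
\maketitle

\section{Introduction}

Fix integers $n,m\ge1$ and put $N=nm$. We view $\bx\in\R^N$ as an $n\times m$ matrix, so that $\bq\bx\in\R^m$ for a row vector $\bq\in\Z^n$, and we write $|\bq|$ for the supremum norm. A \emph{target} is either the empty set or an open convex set $K\subset[-1,1]^m$ whose closure contains the origin. For a family $\ck=(K_\bq)_{\bq\in\Z^n\setminus\{0\}}$ of targets, define
\[
W(n,m;\ck):=\big\{\bx\in[0,1]^N:\bq\bx\in K_\bq+\Z^m\text{ for infinitely many }\bq\big\}.
\]
Weighted approximation is the case $K_\bq=\prod_{j}(-\psi_j(\bq),\psi_j(\bq))$, where $\Psi=(\psi_1,\dots,\psi_m)$ and $0\le\psi_j\le1$; larger values of $\psi_j$ give nothing new. The set is then denoted by $W(n,m;\Psi)$.

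A \emph{dimension function} is a continuous non-decreasing function $f$ on $(0,\infty)$ that tends to $0$ at $0$, and $\hmf$ is the associated Hausdorff measure. We write $f\preceq s$ if $f(r)/r^s$ is non-increasing, $f\prec s$ if this quotient is also unbounded, and $s\preceq f$ if it is non-decreasing.

The Hausdorff dimension of weighted sets was studied by Rynne \cite{Ry}, Wang and Wu \cite{WW}, and Li, Liao, Velani, Wang and Zorin \cite{LLVWZ}. He refined their results to the following statement on Hausdorff measure.

\begin{thm}[{\cite[Theorem 1.6]{He}}]\label{t:He}
Let $f\prec N$ satisfy $(N-a)\preceq f\preceq(N-a+1)$ for an integer $1\le a\le m$. Suppose either that $n\ge2$ and $\Psi(\bq)$ depends only on $|\bq|$, or that every $\psi_j$ is non-increasing in each of $|q_1|,\dots,|q_n|$. Put
\[
t_\bq(\Psi,f)=\min_{1\le i\le m}f\bigg(\frac{\psi_i(\bq)}{|\bq|}\bigg)\bigg(\frac{\psi_i(\bq)}{|\bq|}\bigg)^{m-N}\prod_{j=1}^m\max\bigg\{1,\frac{\psi_j(\bq)}{\psi_i(\bq)}\bigg\}.
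\]
Then $\hmf(W(n,m;\Psi))$ is zero or equal to $\hmf([0,1]^N)$ according as $\sum_\bq t_\bq(\Psi,f)|\bq|^m$ converges or diverges.
\end{thm}

For cubes, the non-monotonic theory is well understood. When $m\ge2$ the sum of the volumes decides the Lebesgue measure, by Gallagher \cite{Ga65} and Beresnevich and Velani \cite{BV}. When $m=1$ it does not \cite{DS}, and the correct criterion is Catlin's series. This was proved by Koukoulopoulos and Maynard \cite{KM} for $n=1$ and by Ram\'irez \cite{Ra} for all $n$. Hausdorff measure versions follow by mass transference \cite{AB,Ra}.

Other shapes were treated under monotonicity assumptions by Gallagher \cite{Ga62} and by Dodson and Kristensen \cite{DK}, who found that rational and irrational directions behave differently. The hyperbolic regions of multiplicative approximation were treated without monotonicity by Fr\"uhwirth and Hauke \cite{FH} and by Hauke-Treuer and Ram\'irez \cite{HR}. The latter paper also shows that the volume sum is not the right criterion for thin rectangles, and raises the question of which geometric properties of the targets matter. None of these results gives a criterion for general convex targets, even for Lebesgue measure.

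\subsection{The zero-full law}
Write $K^r$ for the open Euclidean $r$-neighbourhood of $K$. By a \emph{direction} we mean a primitive vector $\lambda\in\Z^m$, one being fixed from each pair $\pm\lambda$. The width of $K$ in this direction is $\wid_\lambda(K)=\sup_{y,y'\in K}\lambda\cdot(y-y')$. With $\omega(r)=f(r)/r^N$, define
\begin{equation}\label{eq:VL}
V_\bq=\inf_{0<r\le1}\omega\bigg(\frac r{|\bq|}\bigg)\vol(K_\bq^r),\qquad
L_\bq(\lambda)=\inf_{0<r\le1}\omega\bigg(\frac r{|\bq|}\bigg)\wid_\lambda(K_\bq^r),
\end{equation}
both being $0$ if $K_\bq=\emptyset$. Let $\lambda_\bq$ be any direction minimising $L_\bq(\lambda)$, and let $L_\bq$ be the minimum. For $f(r)=r^N$, the numbers $V_\bq$ and $L_\bq$ are the volume and the lattice width of $K_\bq$. Finally, with $\varphi$ denoting Euler's function, set
\[
\Sigma(\ck,f):=\sum_{\bq\ne0}\frac{\varphi(\gcd\bq)}{\gcd\bq}\sum_\lambda\ \inf_{t\ge0}\Bigg\{t+\sum_{\substack{k\ge1:\ \lambda_{k\bq}=\lambda\\ L_{k\bq}>kt}}\frac{V_{k\bq}}k\Bigg\}.
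\]

\begin{thm}\label{t:main}
Let $n,m\ge1$. For every family $\ck$ of targets and every dimension function $f$,
\[
\hmf\big(W(n,m;\ck)\big)=\begin{dcases}0&\text{if }\Sigma(\ck,f)<\infty,\\ \hmf([0,1]^N)&\text{if }\Sigma(\ck,f)=\infty.\end{dcases}
\]
\end{thm}

\begin{rem}
The series is the cost of a cover. Among the copies of the targets lying along one rational hyperplane, the narrow ones are covered together by a single slab, of cost $t$, and the others are covered separately. The theorem says that a null set can always be detected by a cover of this kind. For $m=1$ we have $V_\bq=L_\bq$ and the infimum equals $\sup_kV_{k\bq}/k$, so we recover Catlin's series.
\end{rem}

\begin{rem}\label{r:weighted}
In the weighted setup, suppose that all $\psi_j(\bq)$ are positive and that $\psi_i(\bq)$ is the smallest. Then $\lambda_\bq$ can be taken to be the $i$th coordinate vector, and
\[
V_\bq\asymp\inf_{0<r\le1}\omega\bigg(\frac r{|\bq|}\bigg)\prod_{j=1}^m\max\{\psi_j(\bq),r\},\qquad
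L_\bq\asymp\inf_{0<r\le1}\omega\bigg(\frac r{|\bq|}\bigg)\max\{\psi_i(\bq),r\}.
\]
Let $f$ be as in Theorem \ref{t:He}. The first expression is then monotonic in $r$ between consecutive values $\psi_j(\bq)$, non-increasing before the smallest and non-decreasing after the largest. Hence $V_\bq\asymp t_\bq(\Psi,f)|\bq|^m$.
\end{rem}

\subsection{When the natural series suffices}
Let $s_1(\bq)\le\dots\le s_m(\bq)$ be the semi-axes of the John ellipsoid of a non-empty target $K_\bq$, and let $\mathbf u_\bq$ be a unit vector along a shortest axis.

\begin{cor}\label{c:natural}
In Theorem \ref{t:main} one may replace $\Sigma(\ck,f)$ by $\sum_{\bq\neq0}V_\bq$ under any one of the following conditions.
\begin{enumerate}
\item $n\ge2$ and $K_\bq$ depends only on $|\bq|$.
\item $K_{(k+1)\bv}\subset K_{k\bv}$ for all primitive $\bv\in\Z^n$ and all $k\ge1$.
\item $\liminf_{r\to0}f(r)/r^{N-1}>0$.
\item $m\ge2$ and $s_2(\bq)\ll(\log2|\bq|)^{-c}$ for some $c>0$.
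\item $m\ge2$ and, for some $A\ge1$, $\dist(\lambda,\R\mathbf u_\bq)\gg|\lambda|^{-A}$ uniformly in $\bq$ and in the direction $\lambda$.
\end{enumerate}
\end{cor}

By Remark \ref{r:weighted}, items (1) and (2) contain Theorem \ref{t:He}, and item (3) shows that its hypotheses on $\Psi$ are superfluous when $a\ge2$. To illustrate item (5), let $\psi:\N\to[0,1/2]$ be arbitrary. The system
\[
|(qx_1-p_1)+\sqrt2(qx_2-p_2)|<\psi(q),\qquad|\sqrt2(qx_1-p_1)-(qx_2-p_2)|<1/2
\]
has infinitely many solutions for almost all $(x_1,x_2)$ if and only if $\sum\psi(q)=\infty$. With $0$ in place of $\sqrt2$ this is false, by \cite{DS}. Item (4) is best possible in the following sense.

\begin{prop}\label{p:sharp}
Let $c(q)>0$ tend to $0$. There are functions $\psi_1(q)\le\psi_2(q)\le(\log2q)^{-c(q)}$, supported on $\N$, such that $\sum\psi_1(q)\psi_2(q)=\infty$ and $W(1,2;\Psi)$ is Lebesgue null.
\end{prop}

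We do not treat inhomogeneous approximation, where the targets are moved away from the origin; see \cite{AHR} for recent work on that problem.

\subsection{Structure of the paper}
Sections \ref{s:content} and \ref{s:series} contain preliminaries on Hausdorff content and on the series. Section \ref{s:overlap} gives overlap estimates for convex sets, and Section \ref{s:heavy} proves the main estimate. Theorem \ref{t:main} is deduced in Section \ref{s:proof}, and the remaining results in Section \ref{s:cor}.

Several ideas are borrowed. Enlarging a box until its volume matches its content, and then applying mass transference, is He's method \cite{He}. The use of independence between different rays in $\Z^n$ follows Sprind\v zuk \cite{Sp} and Ram\'irez \cite{Ra}. Lemma \ref{l:round}(2) extends to varying orientations an argument of Hauke-Treuer and Ram\'irez \cite{HR}, which combines Gallagher's joint coprimality condition with GCD sums. The deep arithmetic input is the variance bound of Koukoulopoulos, Maynard and Yang \cite{KMY}. The additional work concerns flat targets, which may be tilted against a rational hyperplane and may belong to infinitely many directions (Sections \ref{ss:weights}--\ref{ss:sparse}).

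Implied constants may depend on $n$, $m$ and on the constants in the hypotheses. We write $|\cdot|_2$ for the Euclidean norm and $(a,b)$ for a greatest common divisor. The letter $p$ denotes a prime, and $\nu(k)$ is the number of primes dividing $k$. Periodic sets and functions are measured on the torus. We often use the following case of the Cauchy--Schwarz inequality, for $F\ge0$:
\begin{equation}\label{eq:CS}
\int F\gg S\quad\text{and}\quad\int F^2\ll S+S^2\quad\Longrightarrow\quad\vol\{F>0\}\gg\min\{1,S\}.
\end{equation}

\section{Hausdorff measure and content}\label{s:content}

The content $\hcf(A)$ is the infimum of $\sum f(\operatorname{diam}B_i)$ over all countable covers of $A$ by balls. If it vanishes, so does $\hmf(A)$. We use the following mass transference principle.

\begin{thm}[{\cite{KR,Zh}; see \cite[Theorem 2.1]{He}}]\label{t:MTP}
Let $f\preceq N$. Let $B_k\subset[0,1]^N$ be balls with radii tending to $0$ whose limsup set has full Lebesgue measure. If $E_k\subset B_k$ are open and $\hcf(E_k)\gg\vol(B_k)$, then $\hmf(\limsup E_k)=\hmf([0,1]^N)$.
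\end{thm}

A \emph{density} is a non-increasing function $\omega:(0,\infty)\to[1,\infty)$. We call $f$ \emph{normalised} if $f(r)/r^N$ is a density.

In the divergence part of Theorem \ref{t:main}, and in Corollary \ref{c:natural}, we may assume that $f$ is normalised. Indeed, put $\tilde\omega(r)=\inf\{\omega(s):0<s\le\min(r,1)\}$. Replacing $\omega$ by $\tilde\omega$ does not change \eqref{eq:VL}, because $K^r$ increases with $r$. If $\tilde\omega(1)=0$, then all $V_\bq$ vanish and both series are zero. Otherwise we rescale $f$ so that $\tilde\omega(1)=1$. For $r\le1$ we have $\tilde f(r):=r^N\tilde\omega(r)=\inf_{0<u\le1}u^{-N}f(ur)\le f(r)$, so $\tilde f$ is a normalised dimension function. If $\tilde\omega$ is unbounded, a set of full $\mathcal H^{\tilde f}$-measure has infinite $\hmf$-measure. If it is bounded, both measures are positive finite multiples of Lebesgue measure.

For a density $\omega$ and a subset $A$ of an $l$-dimensional Euclidean space, let $\cc(A)$ be the infimum of $\sum r_i^l\omega(r_i)$ over covers of $A$ by balls of radii $r_i$. Let $A\subset\R^k\times\R^l$ have slices $A_y\subset\R^l$, and let $Y\subset\R^k$ be measurable. Slicing a cover of $A$ and integrating over $Y$ gives
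\begin{equation}\label{eq:slice}
\cc(A)\gg\vol(Y)\inf_{y\in Y}\cc(A_y).
\end{equation}
We say that $x\in\R^l$ is \emph{$(c,r_0)$-heavy for $(U,\omega)$} if
\[
\cc\big(U\cap B(x,r)\big)\ge cr^l\quad\text{for some }0<r\le r_0.
\]
The next lemma combines Theorem \ref{t:MTP} with the invariance behind Cassels' zero-one law.

\begin{lem}\label{l:full}
Let $f$ be normalised, and let $U_j\subset\R^N$ be open $\Z^N$-periodic sets with $U_{j+1}\cup2U_{j+1}\subset U_j$. Let $0<c<1$, let $r_j\to0$, and put $\omega_j=\max\{1,\omega/\omega(r_j)\}$. Suppose that for every $j$ the $(c,r_j)$-heavy points for $(U_j,\omega_j)$ contain a periodic set of measure at least $c$. Then $\hmf([0,1]^N\cap\bigcap_jU_j)=\hmf([0,1]^N)$.
\end{lem}

\begin{proof}
Let $B$ be a ball of radius $r\le r_j$ witnessing that its centre is heavy. Then
\begin{equation}\label{eq:witness}
\hcf(U_j\cap B)\ge c\,\omega(r_j)r^N.
\end{equation}
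Indeed, a ball of radius at least $r$ already costs $f(r)\ge\omega(r_j)r^N$, while for $s<r$ we have $f(s)=\omega(r_j)s^N\omega_j(s)$.

If $\omega$ is bounded, put $X_j=U_j$. In this case $\hcf\ll_f\vol$, so \eqref{eq:witness} and the weak type maximal inequality give $\vol(X_j)\gg_f1$. If $\omega$ is unbounded, let $X_j$ be the union of the open balls $B$ of radius at most $2^{-j}$ with $\hcf(U_j\cap B)\ge2^{Nj}\vol(B)$. Then $\vol(X_j)\ge c$, by \eqref{eq:witness} with a sufficiently large index.

In both cases $X_{j+1}\cup2X_{j+1}\subset X_j$. So $\bigcap X_j$ has positive measure and is mapped into itself by the doubling map of the torus. By ergodicity it has full measure. This settles the bounded case. In the unbounded case choose, for each $j$, finitely many of the balls $B$ defining $X_j$ that lie in $[0,1]^N$ and cover it up to measure $O(2^{-j})$. Theorem \ref{t:MTP} applies to these balls and the sets $U_j\cap B$, whose limsup set lies in $\bigcap U_j$.
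\end{proof}

\section{Arithmetic estimates and the series $\Sigma(\ck,f)$}\label{s:series}

We quote two results. The first, due to Dyer and Harman \cite{DH}, is that
\begin{equation}\label{eq:DH}
\sum_{q,q'\in Q}\frac{(q,q')}{\sqrt{qq'}}\ll_c(\#Q)^{1+c}
\end{equation}
for every finite $Q\subset\N$ and every $c>0$. The second follows from \cite[Theorem 2]{KMY} and the remark after it. Let $\psi:\N\to[0,1/2]$ have finite support, and put $S=\sum\varphi(d)\psi(d)/d$. Then
\begin{equation}\label{eq:KMY}
\int_0^1\big(\#\{u/d\text{ reduced}:|s-u/d|<\psi(d)/d\}\big)^2\dif s\ll S+S^2
\end{equation}
with an absolute constant. We need weighted forms of both.

\begin{lem}\label{l:gcd}
Let $0<c\le1/2$. For $q$ in a finite subset of $\N$, let $0\le\theta_q\le1$ and $0<\eps_q\ll1$, and put $S=\sum\theta_q\eps_q$. Then
\[
\sum_{q,q'}\theta_q\theta_{q'}(\eps_q\eps_{q'})^{1/2+c}\frac{(q,q')}{\sqrt{qq'}}\ll_cS+S^{3/2}.
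\]
\end{lem}

\begin{proof}
First restrict to those $q$ with $2^{-j-1}<\eps_q\le2^{-j}$. Their weights have sum $T\ll2^jS$. Form a random set $Q$ by keeping each $q$ independently with probability $\theta_q$. H\"older's inequality gives $\E(\#Q)^{1+c}\le T(1+T)^c$. By \eqref{eq:DH}, the restricted sum is $\ll2^{-j(1+2c)}T(1+T)^c\ll2^{-jc}S(1+S)^c$. The kernel is positive semidefinite, since $(q,q')=\sum_{d\mid q,\,d\mid q'}\varphi(d)$. So the ranges can be combined by the triangle inequality for the corresponding seminorm.
\end{proof}

\begin{lem}\label{l:slab}
Consider finitely many tuples $(\lambda_i,d_i,\delta_i,\alpha_i)$, where $\lambda_i$ is a direction, $d_i\in\N$, $0<\delta_i\ll1/d_i$ and $\alpha_i\ge0$. Suppose that the $\alpha_i$ belonging to any one pair $(\lambda,d)$ have sum $O(1)$. Put $S=\sum\alpha_i\varphi(d_i)\delta_i$ and
\[
H(x)=\sum_i\alpha_i\sum_{u\in\Z,\ (u,d_i)=1}\bigg(1+\frac{|\lambda_i\cdot x-u/d_i|}{\delta_i}\bigg)^{-2}.
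\]
Then $\int H^2\ll S+S^2$.
\end{lem}

\begin{proof}
The variables $\lambda\cdot x\bmod1$ are uniformly distributed and pairwise independent, so it suffices to treat $m=1$. After rescaling, we may assume that $d_i\delta_i\le1/2$ and that the weights belonging to each $d$ have sum at most $1$. For $g\ge0$ with Hardy--Littlewood maximal function $Mg$,
\[
\int_\R(1+|s-s_0|/\delta)^{-2}g(s)\dif s\ll\int_{s_0-\delta}^{s_0+\delta}Mg(s)\dif s.
\]
By duality and the $L^2$ maximal inequality, we may therefore replace each kernel by the indicator of $|s-u/d_i|<\delta_i$. Independently for each $d$, choose at most one index $i$ with $d_i=d$, taking $i$ with probability $\alpha_i$. Our function is the expectation of a counting function as in \eqref{eq:KMY}. The corresponding random sum $\tilde S$ has independent terms bounded by $1$, so $\E\tilde S=S$ and $\E\tilde S^2\le S+S^2$. Jensen's inequality finishes the proof.
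\end{proof}

Let $Q\subset\N$, and attach to each $q\in Q$ a direction $\lambda_q$ and numbers $\mu_q,\ell_q\ge0$. The sets $Q(\lambda,d)=\{q\in Q:\lambda_q=\lambda,\ d\mid q\}$ are called \emph{clusters}. Define
\[
\fs(\lambda_q,\mu_q,\ell_q)=\sum_\lambda\sum_{d\ge1}\varphi(d)\inf_{t\ge0}\bigg\{t+\sum_{q\in Q(\lambda,d):\ \ell_q>qt}\frac{\mu_q}q\bigg\}.
\]
Writing $\bq=d\bv$ with $\bv$ primitive, we see that $\Sigma(\ck,f)=\sum_\bv\fs(\lambda_{q\bv},V_{q\bv},L_{q\bv})$.

The quantity $\fs$ is non-decreasing in each $\mu_q$ and $\ell_q$, jointly homogeneous of degree one in them, and monotone and subadditive in $Q$. Keeping only $q=d$, or taking $t=0$, gives
\begin{equation}\label{eq:trivial}
\sum_q\frac{\varphi(q)}q\min\{\mu_q,\ell_q\}\le\fs\le\sum_q\mu_q.
\end{equation}
Also, $\fs$ is at most twice the supremum of its values on finite subsets of $Q$. Indeed, if the infimum for a cluster exceeds $2t$, then the inner sum at $t$ exceeds $t$. So does a finite part of it, and the infimum for that part is at least $t$.

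\begin{lem}\label{l:wide}
Let $0<\eta<1$. If $\mu_q\le1$ and $\ell_q\gg\mu_q^{1-\eta}$ for all $q\in Q$, then $\fs\gg\min\{S,\sqrt S\}$, where $S=\sum\mu_q$.
\end{lem}

\begin{proof}
We may assume that $Q$ is finite and $\ell_q\asymp\mu_q^{1-\eta}>0$. For a given cluster, let $g(s)$ be the sum of $\mu_q/\ell_q$ over its members with $\ell_q>qs$. For every $t\ge0$ and $0<\kappa\le1$,
\[
t+\sum_{\ell_q>qt}\frac{\mu_q}q\ge\int_0^\infty\min\{1,g\}\ge\int_0^\infty(\kappa g-\kappa^2g^2).
\]
Summing with the weights $\varphi(d)$ and using Lemma \ref{l:gcd}, we obtain
\[
\fs\ge\kappa S-\kappa^2\sum_{q,q'}\frac{\mu_q\mu_{q'}}{\sqrt{\ell_q\ell_{q'}}}\frac{(q,q')}{\sqrt{qq'}}\ge\kappa S-O\big(\kappa^2(S+S^{3/2})\big).
\]
Take $\kappa$ to be a small multiple of $1/(1+\sqrt S)$.
\end{proof}

It follows that divergence survives any change of the directions.

\begin{lem}\label{l:directions}
Let $f$ be normalised and $\Sigma(\ck,f)=\infty$. For every choice of directions $\lambda'_\bq$,
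\[
\sum_\bv\fs\big(\lambda'_{q\bv},\min\{1,V_{q\bv}\},\min\{1,L_{q\bv}(\lambda'_{q\bv})\}\big)=\infty.
\]
\end{lem}

\begin{proof}
If $\lambda\ne\lambda'$, these vectors together with $m-2$ suitable coordinate vectors have a non-zero integer determinant. Hence $\vol(K^r)\ll\wid_\lambda(K^r)\wid_{\lambda'}(K^{r'})$ for $r\le r'\le1$. As $\omega\ge1$, this gives $V_\bq\ll L_\bq(\lambda)L_\bq(\lambda')$.

Let $\mathcal A$ be the set of $\bq$ for which $\lambda'_\bq\ne\lambda_\bq$, or $V_\bq>1$, or $L_\bq>1$. By the above and the bound $V_\bq\ll L_\bq$, we have $L_\bq(\lambda'_\bq)\gg\min\{1,V_\bq\}^{1/2}$ on $\mathcal A$. If $\sum_{\mathcal A}V_\bq=\infty$, apply Lemma \ref{l:wide} to each $\bv$. Otherwise $\Sigma(\ck,f)$ still diverges after $\mathcal A$ is removed, by \eqref{eq:trivial}, and outside $\mathcal A$ the two sets of data agree.
\end{proof}

We write $\PP_q$ and $\E_q$ for the law and the expectation of $k=(u,q)$, where $u$ is uniform modulo $q$. Thus $\PP_q(k=q/d)=\varphi(d)/q$ and $\PP_q(e\mid k)=1/e$ for $d,e\mid q$, and the valuations of $k$ at distinct primes are independent. Put
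\[
\cg=\{k\in\N:k/\varphi(k)\le4\}.
\]
Since $\E_q(k/\varphi(k))\le\prod_p(1+1/(p^2-p))<2$, we have $\PP_q(\cg)\ge1/2$.

\section{Overlap estimates for convex sets}\label{s:overlap}

Call a bounded open convex set \emph{balanced} if it has the form $D=z+D_0$, where $D_0=-D_0$ and $z\in CD_0$ for a constant $C=C(m)$. Such a set lies in the symmetric set $(C+1)D_0$, which has comparable volume and widths.

A \emph{frame} consists of vectors $\lambda_1,\dots,\lambda_m\in\R^m$ of determinant $\pm1$ and numbers $w_1,\dots,w_m>0$. We associate with it
\[
\Pi=\{y:|\lambda_i\cdot y|\le w_i\text{ for all }i\},\quad
\Xi=\bigg\{\sum_i\xi_i\lambda_i:|\xi_i|\le\frac1{4mw_i}\bigg\},\quad\eps=w_2\cdots w_m.
\]
Note that $|\xi\cdot y|\le1/4$ for $\xi\in\Xi$ and $y\in\Pi$. We use two kinds of frames.

An \emph{integral frame} of a balanced set $D$ of diameter $O(1)$ is one in which the $\lambda_i$ form a basis of $\Z^m$, the vector $\lambda_1$ is a direction, and
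\[
w_i=2\sup_{y\in D}|\lambda_i\cdot y|,\qquad w_1\le\dots\le w_m\ll1,\qquad w_1\cdots w_m\asymp\vol(D).
\]
To obtain one, consider the norm $\xi\mapsto\sup_D|\xi\cdot y|$. Its unit ball has volume $\asymp1/\vol(D)$, and the coordinate vectors have norm $O(1)$. There is a basis of $\Z^m$ whose norms are comparable to the successive minima, and Minkowski's second theorem gives their product (see \cite[Chapters V and VIII]{Ca}).

For a direction $\lambda$, let $\Lambda=\lambda^\perp\cap\Z^m$, a lattice of covolume $|\lambda|_2$ in $\lambda^\perp$, and let $\Lambda^*$ be its dual. A \emph{$\lambda$-frame} is one in which $\lambda_1=\lambda$, the forms $\lambda_2,\dots,\lambda_m$ restrict to a basis of $\Lambda^*$, and $w_2\le\dots\le w_m\ll1$. An integral frame is a $\lambda_1$-frame. Every balanced set $D$ whose projection to $\lambda^\perp$ has diameter $O(1)$ has a $\lambda$-frame with
\begin{equation}\label{eq:lframe}
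D\subset\Pi,\qquad w_1\asymp\wid_\lambda(D),\qquad w_1\eps\asymp\vol(D).
\end{equation}
To see this, put $B=(C+1)D_0$ and apply the previous construction to $B\cap\lambda^\perp$ and $\Lambda$. By the Hahn--Banach theorem, the resulting forms extend to $\R^m$ with the same suprema on $B$. Finally, $\vol(B)\asymp\vol_{m-1}(B\cap\lambda^\perp)\wid_\lambda(B)/|\lambda|_2$.

Fix a multiple $\beta$ of a Fej\'er kernel such that $\cha_{[-1,1]}(s)\le\beta(s)\ll(1+|s|)^{-2}$ and $\widehat\beta$ vanishes outside $[-1/(4m),1/(4m)]$. For any frame,
\[
\Phi(y):=\prod_i\beta(\lambda_i\cdot y/w_i)\ge\cha_\Pi(y),\qquad|\widehat\Phi|\ll w_1\eps\,\cha_\Xi.
\]
When a frame is attached to an integer $q$, we write $\lambda_{q,i}$, $w_{q,i}$, $\Pi_q$ and so on, and we put $\delta_q=w_{q,1}/q$. For a pair $q,q'$ we always write
\[
a=q'/(q,q'),\qquad b=q/(q,q'),\qquad\text{so that}\quad(ab)^{-1/2}=(q,q')/\sqrt{qq'}.
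\]

\begin{lem}\label{l:count}
Let $l\le m$, $a\in\N$ and $0<v_1\le\dots\le v_l\ll1$. Suppose that $\cn\subset\{\xi\in a\Z^l:|\xi_i|\le1/(4mv_i)\text{ for all }i\}$ spans a subspace $Y\ne0$. Then
\[
a\le1/(4mv_1)\quad\text{and}\quad v_1\cdots v_l\,\#\cn\ll a^{-\dim Y}.
\]
If the $i$th coordinate vector is not in $Y$, then $v_1\cdots v_l\,\#\cn\ll v_i/a$.
\end{lem}

\begin{proof}
Let $j$ be the number of indices $h$ with $4mav_h\le1$. Only the first $j$ coordinates can be non-zero on $\cn$, so $j\ge\dim Y\ge1$. For $h\le j$ the $h$th coordinate takes $O(1/(av_h))$ values. This gives the first two bounds. Under the last hypothesis, deleting the $i$th coordinate is injective on $Y$. In particular, one of the first $j$ coordinates remains, and the same count gives the last bound.
\end{proof}

\begin{lem}\label{l:round}
For $q$ in a finite subset of $\N$, let $D_q$ be a balanced set of diameter $O(1)$ and volume $\mu_q$, equipped with an integral frame. Let $E=\bigcup_qq^{-1}(\Z^m+D_q)$.
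\begin{enumerate}
\item We have $\vol(E)\gg\min\{1,\sum\mu_q^{25/24}\}$.
\item If $m\ge2$ and $\eps_q\le\mu_q^{1/48}$ for all $q$, then $\vol(E)\gg\min\{1,\sum\mu_q\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $I_q(x)=\sum_{\bp\in\Z^m}\cha_{D_q}(qx-\bp)$. Majorising $\cha_{D_q}$ by $\Phi_q$ and applying Parseval's identity, we get
\[
\int I_qI_{q'}\ll\mu_q\mu_{q'}\#\cn,\qquad\cn=q(\Xi_q\cap\Z^m)\cap q'(\Xi_{q'}\cap\Z^m).
\]
Let $Y$ be the span of $\cn$. If $Y\ne0$, Lemma \ref{l:count} applies to $\cn/q\subset a\Z^m$ and to $\cn/q'\subset b\Z^m$, in the respective bases. The geometric mean of the two bounds is $\#\cn\ll(\mu_q\mu_{q'}ab)^{-1/2}$. Thus $F=\sum\mu_q^{1/24}I_q$ has mean $S=\sum\mu_q^{25/24}$, and
\[
\int F^2\ll S^2+\sum_{q,q'}(\mu_q\mu_{q'})^{13/24}(ab)^{-1/2}\ll S+S^2
\]
by Lemma \ref{l:gcd} for the numbers $\mu_q^{25/24}$, with $c=1/50$. This proves (1).

For (2), let $I_q^*$ be the part of $I_q$ with $\gcd(\lambda_{q,1}\cdot\bp,\lambda_{q,2}\cdot\bp,q)=1$. Its mean is at least $6\mu_q/\pi^2$. Put $S=\sum\mu_q$. Consider a pair with $\int I_q^*I_{q'}^*\ne0$, ordered so that $w_{q,2}\le w_{q',2}$, and choose admissible $\bp,\bp'$ whose pieces meet. For $\xi\in\cn$, the number $\xi\cdot(\bp/q-\bp'/q')$ is an integer of absolute value at most $1/2$. Hence
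\begin{equation}\label{eq:annihilate}
Y\text{ annihilates }\bp/q-\bp'/q'.
\end{equation}

The pairs with $Y=0$ contribute $O(S^2)$ to $\int(\sum I_q^*)^2$.

If $Y$ contains $\lambda_{q,1}$ and $\lambda_{q,2}$, then $b$ divides $\lambda_{q,1}\cdot\bp$ and $\lambda_{q,2}\cdot\bp$ by \eqref{eq:annihilate}. So $b=1$ and $q=q'/a$. The overlap is $O(\mu_{q'}a^{-2})$ by Lemma \ref{l:count}, and these pairs contribute $O(S)$.

For the other pairs, Lemma \ref{l:count} gives $\#\cn\ll w_{q,2}^{1/2}(\mu_q\mu_{q'}ab)^{-1/2}$. Since $w_{q,2}^{2(m-1)}\le\eps_q\eps_{q'}\le(\mu_q\mu_{q'})^{1/48}$, they contribute $O(S+S^{3/2})$ by Lemma \ref{l:gcd}. Now use \eqref{eq:CS}.
\end{proof}

Next let $m\ge2$, fix a direction $\lambda$, and work on the cylinder $\R^m/\Lambda$. Given $q$ and a $\lambda$-frame, put $J_q(x)=\sum_{\bp\in\Lambda}\cha_{\Pi_q}(qx-\bp)$. The dual group of the cylinder consists of the $\xi\in\R^m$ that restrict to elements of $\Lambda^*$. It is a union of lines $\{\xi_0+s\lambda\}$, each carrying the measure $\mathrm ds$. The Fourier transform of the majorant $\sum_{\bp\in\Lambda}\Phi_q(qx-\bp)$ is $O(\delta_q\eps_q)$. It is supported on those $\xi\in q\Xi_q$ that restrict to elements of $q\Lambda^*$, and this set meets each line in a segment of measure $O(1/\delta_q)$. By Plancherel's theorem, for all $x_0,x_0'$,
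\begin{equation}\label{eq:cylinder}
\int_{\R^m/\Lambda}J_q(x-x_0)J_{q'}(x-x_0')\dif x\ll\eps_q\eps_{q'}\min\{\delta_q,\delta_{q'}\}\,\#\cn',
\end{equation}
where $\cn'$ is the set of elements of $q\Lambda^*\cap q'\Lambda^*$ that are restrictions of vectors in $q\Xi_q\cap q'\Xi_{q'}$. Lemma \ref{l:count} applies to $\cn'/q\subset a\Lambda^*$ with the numbers $w_{q,2},\dots,w_{q,m}$, and similarly to $\cn'/q'\subset b\Lambda^*$.

For $q=dk$, let $k^\flat$ be the product of the primes $p\mid k$ with $p\le1/w_{q,2}$.

\begin{lem}\label{l:cluster}
Fix $\lambda$ and $d$. For finitely many $q=dk$ with $k\in\cg$, let a $\lambda$-frame and a weight $\theta_q\in[0,1]$ be given, with $\sum\theta_q\eps_q\ll1$. Then
\[
\int_{\R^m/\Lambda}\bigg(\sum_q\theta_q\sum_{\bp\in\Lambda,\ (\lambda_{q,2}\cdot\bp,\,k^\flat)=1}\cha_{\Pi_q}(qx-\bp)\bigg)^2\dif x\ll\sum_q\theta_q\eps_q\delta_q.
\]
\end{lem}

\begin{proof}
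Expand the square and use \eqref{eq:cylinder}. Consider a pair $q,q'$ with non-zero overlap, ordered so that $w_{q,2}\le w_{q',2}$, and let $Y$ be the span of $\cn'$. As before, \eqref{eq:annihilate} holds for some admissible $\bp,\bp'$. The pairs with $Y=0$ give an acceptable total, since $\sum\theta_q\eps_q\ll1$.

Suppose that $Y$ contains the restriction of $\lambda_{q,2}$. Then $b\mid\lambda_{q,2}\cdot\bp$. Also $b\mid q/d$, and $b\le1/w_{q',2}\le1/w_{q,2}$ by Lemma \ref{l:count}. The coprimality condition forces $b=1$, so $q=q'/a$ with $a\mid q'/d$. The pair contributes $O(\theta_{q'}\eps_{q'}\delta_{q'}/a)$. This is acceptable, because $\sum_{a\mid k}1/a\le k/\varphi(k)\le4$ for $k\in\cg$.

For the remaining pairs, $\#\cn'\ll w_{q,2}^{1/2}(\eps_q\eps_{q'}ab)^{-1/2}$. With $c=1/(4m-4)$, their total is
\[
\ll\int_0^\infty\sum_{\delta_q,\delta_{q'}>s}\theta_q\theta_{q'}\frac{(\eps_q\eps_{q'})^{1/2+c}}{\sqrt{ab}}\dif s\ll\int_0^\infty\sum_{\delta_q>s}\theta_q\eps_q\dif s=\sum_q\theta_q\eps_q\delta_q,
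\]
by Lemma \ref{l:gcd}.
\end{proof}

\section{Lebesgue measure of the set of heavy points}\label{s:heavy}

In this section $\omega$ is an arbitrary density, and all constants depend only on $m$. For $q\in\N$ and a non-empty target $K_q$, define $V_q$ and $L_q(\lambda)$ by \eqref{eq:VL} with $q$ in place of $|\bq|$.

\begin{prop}\label{p:key}
There are constants $c,C>0$ and directions $\lambda_q$, each depending only on $q$, $K_q$ and $\omega$, with the following property. For a finite set $Q\subset\N$, put
\[
U=\bigcup_{q\in Q}q^{-1}(\Z^m+K_q),\qquad\fs=\fs\big(\lambda_q,\min\{1,V_q\},\min\{1,L_q(\lambda_q)\}\big).
\]
Then the $(c,C/\min Q)$-heavy points for $(U,\omega)$ contain a periodic set of measure $\gg\min\{1,\fs\}$.
\end{prop}

In the proof we call such points simply \emph{heavy}.

\subsection{Enlarging the targets}
By John's theorem, there are a point $z$ and an open rectangular box $\mathcal R$ centred at $0$ with $z+\mathcal R\subset K_q\subset z+m^{3/2}\mathcal R$. The box $z+\mathcal R$ is balanced, since $0\in\overline{K_q}$. We replace $K_q$ by this box. This makes $U$ smaller and changes $V_q$ and $L_q(\lambda)$ by bounded factors. Let $s_1\le\dots\le s_m$ be its side lengths, so that $\vol(K_q^r)\asymp\prod(s_i+r)$.

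As $\omega\ge1$, we have $\vol(K_q)\le V_q$. Let $\rho=\rho_q\in[0,1]$ be maximal with $\vol(K_q^\rho)\le V_q$, where $K_q^0=K_q$. Put
\[
D_q=K_q^\rho,\qquad\mu_q=\vol(D_q)\asymp\min\{1,V_q\}.
\]
Choose an integral frame of $D_q$, and set $\lambda_q=\lambda_{q,1}$ and $\ell_q=\min\{1,L_q(\lambda_q)\}$. It suffices to prove the proposition with $\fs=\fs(\lambda_q,\mu_q,\ell_q)$. The definition of $V_q$ gives
\begin{equation}\label{eq:rho}
\omega(r/q)\gg\prod_{i=1}^m\frac{s_i+\rho}{s_i+r}\qquad(0<r\le\rho).
\end{equation}

\begin{lem}\label{l:enlarge}
Every point of $q^{-1}(\Z^m+D_q)$ is heavy.
\end{lem}

\begin{proof}
If $\rho=0$, this holds because $U$ is open and $\omega\ge1$. Otherwise let $y\in D_q$. Within distance $O(\rho)$ of $y$ there is a box $K'\subset K_q$ with sides $\min\{s_i,\rho\}$. By \eqref{eq:rho}, the proportion of $K'$ lying in a ball of radius $r\le\rho$ is
\[
\ll\prod_i\frac{\min\{s_i,r\}}{\min\{s_i,\rho\}}\asymp\frac{r^m}{\rho^m}\prod_i\frac{s_i+\rho}{s_i+r}\ll\frac{r^m}{\rho^m}\,\omega(r/q).
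\]
The final bound is trivial for $r>\rho$. Summing over a cover, we get $\cc(K'/q)\gg(\rho/q)^m$.
\end{proof}

By Lemmas \ref{l:enlarge} and \ref{l:round}(1), we may assume that all $\mu_q$ are smaller than a constant of our choice.

If $m=1$, then $\ell_q\asymp\mu_q$, so $\fs\ll\sum_d\varphi(d)\max_{d\mid q}\mu_q/q$. For each $d$ choose a maximising $q$. Applying Lemma \ref{l:slab} and \eqref{eq:CS} to the intervals $u/d+D_q/q$ with $(u,d)=1$ proves the proposition.

From now on $m\ge2$. By Lemma \ref{l:round}(2), \eqref{eq:trivial} and the subadditivity of $\fs$, we may assume that every $q\in Q$ is \emph{flat}, meaning that
\begin{equation}\label{eq:flat}
\eps_q>\mu_q^{1/48}.
\end{equation}

\subsection{Choice of weights}\label{ss:weights}

\begin{lem}\label{l:weights}
There are numbers $t_{\lambda,d}\ge0$ and $\theta_{q,d}\in[0,1]$, for $q\in Q$ and $d\mid q$, such that
\[
M:=\sum_{\lambda,d}\varphi(d)t_{\lambda,d}=\min\{1,\fs/4\},\qquad\sum_{q\in Q(\lambda,d)}\theta_{q,d}\frac{\mu_q}q=t_{\lambda,d},
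\]
and such that $\theta_{q,d}>0$ implies $q/d\in\cg$ and $\ell_q\ge qt_{\lambda_q,d}$.
\end{lem}

\begin{proof}
Fix an ordering of $Q$ along which $\ell_q/q$ is non-decreasing. Go through each cluster in this order with a running total $s$, initially $0$. At $q$, replace $s$ by $\min\{s+\mu_q/q,\ell_q/q\}$, and call the increment $x_{q,d}$. Thus $x_{q,d}=\min\{\mu_q/q,\ell_q/q-s\}\ge0$.

Let $t$ be the last value $\ell_q/q$ that the running total attains at its own step, or $t=0$ if there is none. The final total is at least $t+\sum_{\ell_q>qt}\mu_q/q$. Hence $\sum_{q,d}\varphi(d)x_{q,d}\ge\fs$.

If $d\mid d'$, then $Q(\lambda,d')\subset Q(\lambda,d)$. By induction, the running total for $d'$ never exceeds that for $d$. So $x_{q,d}\le x_{q,d'}$ when $d\mid d'\mid q$. Thus $x_{q,q/k}$ and $\cha_\cg(k)$ are both non-increasing functions of the valuations of $k$. By Harris' correlation inequality \cite{Ha},
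\[
\E_q\big(x_{q,q/k}\cha_\cg(k)\big)\ge\tfrac12\,\E_q(x_{q,q/k}).
\]
We may therefore set $x_{q,d}=0$ for $q/d\notin\cg$ and still have $\sum\varphi(d)x_{q,d}\ge\fs/2$.

Let $2t_{\lambda,d}$ be the new total of the cluster. By construction, its members with $\ell_q<qt_{\lambda,d}$ contribute at most $t_{\lambda,d}$. Discard them, decrease the other $x_{q,d}$ until their sum is $t_{\lambda,d}$, and put $\theta_{q,d}=qx_{q,d}/\mu_q$. Finally, multiply all $t_{\lambda,d}$ and $\theta_{q,d}$ by a common factor at most $1$ to obtain the stated value of $M$.
\end{proof}

Consider a cluster with $t=t_{\lambda,d}>0$. Call it \emph{dense} if its members with $\delta_q<t$ contribute at least $t/2$ to $\sum\theta_{q,d}\mu_q/q$, and \emph{sparse} otherwise. In a dense cluster we keep only the weights with $\delta_q<t$, and in a sparse cluster only those with $\delta_q\ge t$. In both cases
\begin{equation}\label{eq:mass}
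\sum_{q\in Q(\lambda,d)}\theta_{q,d}\mu_q/q\asymp t.
\end{equation}
One of the two kinds accounts for at least half of $M$. We show in either case that the heavy points have measure $\gg M$.

Fix $\be_0\in\Z^m$ with $\lambda\cdot\be_0=1$. For $q=dk$, the points $\bp/q$ on the hyperplane $\lambda\cdot x=u/d$ are given by $\bp\in uk\be_0+\Lambda$. Translation by $-u\be_0/d$ moves them to $\Lambda/q$ and preserves $\bp$ modulo $k$. Therefore Lemma \ref{l:cluster} applies along each of these hyperplanes.

\subsection{Dense clusters}
Here the enlarged pieces may overlap heavily, while the original pieces, being tilted differently, do not. So we estimate the content of their union directly.

\begin{lem}\label{l:dense}
Let $Q(\lambda,d)$ be dense, let $t=t_{\lambda,d}$ and let $u\in\Z$. The heavy points contain a $\Lambda$-periodic subset of the slab $|\lambda\cdot x-u/d|<t$ of relative measure $\gg1$.
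\end{lem}

\begin{proof}
We use only the pieces attached to the central hyperplane, so we may take $u=0$. Let $q$ range over the members with $\theta_q:=\theta_{q,d}>0$. Put
\[
\be=\frac\lambda{|\lambda|_2},\quad R=\frac t{|\lambda|_2},\quad h_q=\frac{\wid_\lambda(K_q)}{q|\lambda|_2},\quad h=\min_qh_q,\quad\tau_q=\frac{s_1}q,\quad\tau_q^*=\frac{s_1+\rho}q,
\]
where $s_i$ and $\rho$ belong to $K_q$. Since $\wid_\lambda(D_q)\le w_{q,1}<qt\le\ell_q\le1$, we have $\tau_q\le h_q<R$ and $\tau_q^*<R\le1/q$.

\smallskip
\noindent\textbf{Step 1: two bounds for $\omega$.} For all $r>0$,
\begin{equation}\label{eq:AB}
r\omega(r)\gg R\min\{1,r/h\}\qquad\text{and}\qquad r\omega(r)\gg\tau_q^*\min\{1,r/\tau_q\}.
\end{equation}
For the first, choose $q$ with $h_q=h$. The inequality $L_q(\lambda)\ge qt$ says that $\omega(r)(h+2r)\ge R$ for $r\le1/q$, and this is trivial for larger $r$. For the second, \eqref{eq:rho} gives $\omega(r)(\tau_q+r)\gg\tau_q^*$ for $r\le\rho/q$, and again this is trivial for larger $r$.

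Put $\sigma_q=\max\{\tau_q,\tau_q^*h/R\}$. By \eqref{eq:AB}, an interval $J\subset\R$ of length $\tau_q/2$ satisfies
\begin{equation}\label{eq:chord}
\cc(J)\gg R\min\{1,\sigma_q/h\}.
\end{equation}

\smallskip
\noindent\textbf{Step 2: the shape of $K_q$.} We have $s_1+\rho\le w_{q,1}$, and hence $\mu_q\ll w_{q,1}(s_2+\rho)$. By \eqref{eq:flat}, $s_2+\rho\gg\mu_q^{1/48}$ and $w_{q,1}\ll\mu_q^{47/48}$. So $w_{q,1}/s_2$ is as small as we wish. It follows that $\mu_q\asymp q\tau_q^*s_2\cdots s_m$. It also follows that $\be$ is nearly parallel to the shortest edge of $K_q$, because its components along the other edges are at most $w_{q,1}/s_2$.

Let $P_q$ be the central cross-section of $K_q$ perpendicular to that edge, shrunk by a factor $2$ about its centre. Then
\begin{equation}\label{eq:inside}
P_q+(-s_1/4,s_1/4)\be\subset K_q.
\end{equation}
With $\pi$ denoting the orthogonal projection to $\lambda^\perp$, define
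\[
D_q'=P_q+(-q\sigma_q,q\sigma_q)\be,\qquad D_q''=\pi(P_q)+(-q,q)\be.
\]
Since $q\sigma_q\ge s_1$, the set $D_q'$ contains a concentric copy of $K_q$ scaled by a constant. Hence $D_q'$ is balanced, and so is $D_q''$. Choose $\lambda$-frames for them as in \eqref{eq:lframe}, with parameters $\eps_q'$ and $\eps_q''$. Then
\[
\vol(D_q')\asymp\frac{\mu_q\sigma_q}{\tau_q^*},\quad\eps_q'\ll\frac{\vol(D_q')}{q|\lambda|_2h},\qquad
\vol(D_q'')\asymp\frac{\mu_q}{\tau_q^*},\quad\eps_q''\asymp\frac{\vol(D_q'')}{q|\lambda|_2}.
\]

\smallskip
\noindent\textbf{Step 3: second moments.} The weights $\theta_q'=\theta_q\tau_q^*h/(R\sigma_q)$ and $\theta_q''=\theta_q\tau_q^*/R$ lie in $[0,1]$. Both $\theta_q'\eps_q'$ and $\theta_q''\eps_q''$ are $O(\theta_q\mu_q/(qt))$, so their sums are $O(1)$ by \eqref{eq:mass}. Let $\Lambda_q$ be the set of $\bp\in\Lambda$ satisfying the coprimality condition of Lemma \ref{l:cluster} for both frames. Modulo a prime, two non-zero linear forms are independent or proportional. So $\Lambda_q$ has density at least $(\varphi(k)/k)^2\ge1/16$ in $\Lambda$, where $k=q/d$. Put
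\[
F'(x)=\sum_q\theta_q'\sum_{\bp\in\Lambda_q}\cha_{D_q'}(qx-\bp),\qquad F''(x)=\sum_q\theta_q''\sum_{\bp\in\Lambda_q}\cha_{D_q''}(qx-\bp).
\]
By \eqref{eq:mass} and Lemma \ref{l:cluster}, their integrals over $\R^m/\Lambda$ satisfy
\[
\int F'\asymp|\lambda|_2h,\qquad\int(F')^2\ll|\lambda|_2h,\qquad\int(F'')^2\ll|\lambda|_2.
\]
For $y\in\lambda^\perp$, let $Z_j(y)=\int_\R F'(y+s\be)^j\dif s$. Note that $Z_1(y)=2hF''(y)$. Averaging over $\lambda^\perp/\Lambda$, we get $\E Z_1\asymp h$, $\E Z_1^2\ll h^2$ and $\E Z_2\ll h$. By the Paley--Zygmund and Markov inequalities, there is a periodic set $Y\subset\lambda^\perp$ of relative measure $\gg1$ on which $Z_1\gg h$ and $Z_2\ll h$. For $y\in Y$, the function $F'$ is positive on a subset of $y+\R\be$ of length at least $Z_1^2/Z_2\gg h$.

\smallskip
\noindent\textbf{Step 4: content on a line.} Fix $y\in Y$. The subset just described is a finite union of intervals of lengths $2\sigma_q$. Select disjoint ones $I_i$ of total length $\gg h$. By \eqref{eq:inside}, each $I_i$ contains a concentric interval $J_i\subset U$ of length $\tau_q/2$, which lies within distance $R$ of $\lambda^\perp$. We claim that $\cc(\bigcup J_i)\gg R$.

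Take a cover by intervals $B_j$ of radii $r_j$, and let $\Omega=\sum r_j\omega(r_j)$. By \eqref{eq:AB} we may assume that all $r_j<h$, and then $\Omega\gg(R/h)\sum r_j$. If $J_i$ meets some $B_j\not\subset I_i$, then $I_i$ lies in the concentric dilate $9B_j$. The intervals $I_i$ of this kind therefore have total length $O(h\Omega/R)$. Each remaining $J_i$ is covered by intervals contained in $I_i$, and these subcovers are disjoint, so \eqref{eq:chord} can be summed over them. Altogether
\[
\Omega\gg R\sum_i\min\{1,\operatorname{length}(I_i)/h\}\gg R.
\]

\smallskip
\noindent\textbf{Step 5: conclusion.} By Fubini's theorem, a proportion $\gg1$ of the points $y_0\in\lambda^\perp$ satisfy $\vol_{m-1}(Y\cap B(y_0,R))\gg R^{m-1}$. For such $y_0$ and $|s|<R$, Step 4 and \eqref{eq:slice} give $\cc(U\cap B(y_0+s\be,3R))\gg R^m$. As $R\le1/\min Q$, the point $y_0+s\be$ is heavy.
\end{proof}

Suppose that the dense clusters account for at least half of $M$. Take the sets given by Lemma \ref{l:dense} for all dense clusters and all reduced residues $u$ modulo $d$, periodise their indicators, and add. The resulting function has integral $\gg M$ and is positive only at heavy points. It is $O(H)$, where $H$ is the function of Lemma \ref{l:slab} for the tuples $(\lambda,d,t_{\lambda,d},1)$. So \eqref{eq:CS} proves Proposition \ref{p:key} in this case.

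\subsection{Sparse clusters}\label{ss:sparse}
Now suppose that the sparse clusters account for at least half of $M$, and set all other weights equal to zero. By Lemmas \ref{l:round}(1) and \ref{l:enlarge}, we may assume that
\begin{equation}\label{eq:small}
\sum_q\mu_q^{25/24}\le M\le1.
\end{equation}
In each cluster, $\sum_q\theta_{q,d}\eps_q\asymp\sum_q\theta_{q,d}\mu_q/(q\delta_q)\ll1$ by \eqref{eq:mass}. Hence Lemma \ref{l:slab} gives $\int H^2\ll M$ for
\[
H=\sum_qH_q,\qquad H_q(x)=\sum_{d\mid q}\theta_{q,d}\eps_q\sum_{(u,d)=1}\bigg(1+\frac{|\lambda_q\cdot x-u/d|}{\delta_q}\bigg)^{-2}.
\]
Let $T_q(y)=\prod_i\max\{0,1-|\lambda_{q,i}\cdot y|/w_{q,i}\}$, so that $2^{-m}\cha_{D_q}\le T_q\le\cha_{\Pi_q}$. For $q=dk$, define
\[
F_{q,d}(x)=\sum_{\substack{\bp\in\Z^m:\ (\lambda_{q,1}\cdot\bp,\,q)=k\\(\lambda_{q,2}\cdot\bp,\,k^\flat)=1}}T_q(qx-\bp),\qquad F_q=\sum_{d\mid q}\theta_{q,d}F_{q,d},\qquad F=\sum_qF_q.
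\]
We shall prove that
\begin{equation}\label{eq:goal}
\int F^2\ll M+\int H^2+\int FH.
\end{equation}
By the Cauchy--Schwarz inequality, this implies $\int F^2\ll M$. The function obtained from $F$ by replacing $T_q$ with $\cha_{D_q}$ is $O(F)$, has integral $\gg M$ because $k\in\cg$, and is positive only at heavy points. So \eqref{eq:goal} and \eqref{eq:CS} will complete the proof of Proposition \ref{p:key}.

Each term of $F_{q,d}$ is centred on a hyperplane $\lambda_q\cdot x=u/d$ with $u/d$ reduced. We split $\int F^2$ according to the two hyperplanes involved.

\smallskip
\noindent\textbf{Case 1: the hyperplanes coincide.} By Lemma \ref{l:cluster} and \eqref{eq:mass}, these terms contribute $\ll\sum\varphi(d)t_{\lambda,d}\le M$.

\smallskip
\noindent\textbf{Case 2: they are parallel and distinct.} A non-zero overlap requires
\[
\frac1{qa}=\frac1{q'b}\le\bigg|\frac ud-\frac{u'}{d'}\bigg|\le\delta_q+\delta_{q'}.
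\]
By symmetry, assume that $\delta_q\ge1/(2qa)$. Then $w_{q,2}\ge w_{q,1}\ge1/(2a)$, so $\cn'=\{0\}$ by Lemma \ref{l:count}. By \eqref{eq:cylinder}, the overlap on the cylinder is
\[
\ll\eps_q\eps_{q'}\min\{\delta_q,\delta_{q'}\}\ll\eps_q\eps_{q'}\int_\R\bigg(1+\frac{|s-u/d|}{\delta_q}\bigg)^{-2}\bigg(1+\frac{|s-u'/d'|}{\delta_{q'}}\bigg)^{-2}\dif s.
\]
Summing with the weights, we see that these terms contribute $O(\int H^2)$.

\smallskip
\noindent\textbf{Case 3: they are not parallel.} Here we use the following estimate.

\begin{lem}\label{l:transverse}
If $\lambda_q\ne\lambda_{q'}$, then
\[
\int F_qF_{q'}\ll\int H_qF_{q'}+\mu_q\mu_{q'}(\eps_q\eps_{q'})^{-3/2}a^{-1/4}.
\]
\end{lem}

\begin{proof}
Let $G_q\ge F_q$ be obtained by replacing $T_q$ with $\Phi_q$ and dropping the condition on $\lambda_{q,2}\cdot\bp$. This is a trigonometric polynomial with coefficients $O(\mu_q)$. Its frequencies $\xi=\sum\xi_i\lambda_{q,i}$ satisfy $q\mid\xi_i$ and $|\xi_i|\le q/w_{q,i}$ for $i\ge2$. They therefore lie on $O(1/\eps_q)$ lines parallel to $\lambda_q$. The line through $0$ gives the average of $G_q$ along $\lambda_q^\perp$, which is $O(H_q)$. It remains to show that each of the other lines $\mathcal L$ satisfies
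\begin{equation}\label{eq:line}
\sum_{\xi\in\mathcal L\cap\Z^m}|\widehat{F_{q'}}(\xi)|\ll\mu_{q'}\,\eps_q^{-1/2}\eps_{q'}^{-3/2}a^{-1/4}.
\end{equation}
Some coordinate $\xi_i$ with $i\ge2$ is constant and non-zero on $\mathcal L$. So there is an integer $1\le\gamma\ll1/\eps_q$ such that $\gcd(\xi)\mid q\gamma$ for all $\xi\in\mathcal L\cap\Z^m$.

Let $q'=dk$, with $k^\flat$ formed from the frame of $q'$, and write $\xi=\sum\xi_i'\lambda_{q',i}$. The coefficient $\widehat{F_{q',d}}(\xi)$ vanishes unless $\xi_2'=jq'/k^\flat$ for some $j\in\Z$, and $q'\mid\xi_i'$ for $i\ge3$. In that case, in terms of Ramanujan sums,
\[
|\widehat{F_{q',d}}(\xi)|\ll\mu_{q'}\frac{|c_d(\xi_1')|}{q'}\frac{|c_{k^\flat}(j)|}{k^\flat}\prod_{i\ge2}\bigg(1+\frac{w_{q',i}|\xi_i'|}{q'}\bigg)^{-2}.
\]
Since $d$ divides $\xi_2',\dots,\xi_m'$, the number $(d,\xi_1')$ divides $\gcd(\xi)$, and so it is at most $\gamma(d,q)$. Comparing valuations shows that $d/(d,q)=a/(a,k)$. Hence
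\[
|c_d(\xi_1')|\le\frac{\varphi(d)}{\varphi(d/(d,\xi_1'))}\ll\varphi(d)\bigg(\frac{\gamma\,(a,k)}a\bigg)^{1/2}.
\]
The map $\xi\mapsto(\xi_2',\dots,\xi_m')$ is injective on $\mathcal L$, because $\lambda_q\ne\lambda_{q'}$. Also $\sum_{j\bmod k^\flat}|c_{k^\flat}(j)|\le2^{\nu(k^\flat)}k^\flat$. Summing first over $\xi$ and then over $d$, we bound the left side of \eqref{eq:line} by a constant times
\[
\frac{\mu_{q'}}{\eps_{q'}}\Big(\frac\gamma a\Big)^{1/2}\,\E_{q'}\big(2^{\nu(k^\flat)}(a,k)^{1/2}\big).
\]
Finally,
\[
\E_{q'}4^{\nu(k^\flat)}\le\prod_{p\le1/w_{q',2}}(1+3/p)\ll\eps_{q'}^{-1},\qquad\E_{q'}(a,k)\le\sum_{e\mid a}1\ll a^{1/2}.
\]
The Cauchy--Schwarz inequality now gives \eqref{eq:line}.
\end{proof}

Order each pair in Case 3 so that $a\ge b$. The first terms in Lemma \ref{l:transverse} add up to at most $\int FH$. By \eqref{eq:flat} and the weighted arithmetic-geometric mean inequality, the second term is at most
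\[
(\mu_q\mu_{q'})^{31/32}(ab)^{-1/8}\le(\mu_q\mu_{q'})^{3/4}(ab)^{-1/2}+(\mu_q\mu_{q'})^{25/24}.
\]
The sum over all pairs is $O(M)$, by \eqref{eq:small} and Lemma \ref{l:gcd} for the numbers $\mu_q^{25/24}$. This proves \eqref{eq:goal}, and with it Proposition \ref{p:key}.

\section{Hausdorff measure of $W(n,m;\ck)$}\label{s:proof}

Throughout, we write $\bq=q\bv$ with $q\in\N$ and $\bv$ primitive, and we ignore empty targets.

\subsection{Convergence part}
Suppose that $\Sigma(\ck,f)<\infty$. For $d\mid q$, let $E_{\bq,d}$ be the set of $\bx\in[0,1]^N$ such that $\bq\bx-\bp\in K_\bq$ for some $\bp\in\Z^m$ with $(\lambda_\bq\cdot\bp,q)=q/d$. There are $\varphi(d)q^{m-1}$ such $\bp$ modulo $q$, and the map $\bx\mapsto\bv\bx$ between tori preserves measure. So for $r\le1$ the $r/(n|\bq|)$-neighbourhood of $E_{\bq,d}$ has measure $\ll\varphi(d)\vol(K_\bq^r)/q$. Covering $E_{\bq,d}$ by balls of diameter $r/|\bq|$ and optimising over $r$ gives
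\[
\hcf(E_{\bq,d})\ll\varphi(d)V_\bq/q.
\]
Since $0\in\overline{K_\bq}$, the set $E_{\bq,d}$ is contained in
\[
\big\{\bx\in[0,1]^N:|\lambda_\bq\cdot\bv\bx-u/d|\le2\wid_{\lambda_\bq}(K_\bq)/q\text{ for some $u$ coprime to $d$}\big\}.
\]
By the same argument, this union of slabs has content $O(\varphi(d)L_\bq/q)$.

Fix $\bv$, a cluster $Q(\lambda,d)$ and $t\ge0$. Among the members with $L_{q\bv}\le qt$, choose one for which $\wid_\lambda(K_{q\bv})/q$ is at least half of the supremum. Its slabs contain $E_{q\bv,d}$ for all these members. Covering the other members separately, we get
\[
\hcf\bigg(\bigcup_{q\in Q(\lambda,d)}E_{q\bv,d}\bigg)\ll\varphi(d)\inf_{t\ge0}\bigg\{t+\sum_{q\in Q(\lambda,d):\ L_{q\bv}>qt}\frac{V_{q\bv}}q\bigg\}.
\]
These bounds are summable over $(\bv,\lambda,d)$. So the points lying in infinitely many of these unions form a set of content zero.

Every other point of $W(n,m;\ck)$ lies in $E_{q\bv,d}$ for infinitely many $q$, with $\bv$ and $d$ fixed. By \eqref{eq:trivial} and $V_\bq\ll L_\bq$, the series $\sum_qV_{q\bv}/q$ converges. Thus these points also form a set of content zero, and $\hmf(W(n,m;\ck))=0$.

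\subsection{Divergence part}
Suppose that $\Sigma(\ck,f)=\infty$ and that $f$ is normalised. Put
\[
U_j=\bigcup_{|\bq|\ge j}\big\{\bx\in\R^N:\bq\bx\in2^{-j}K_\bq+\Z^m\big\}.
\]
Since $K_\bq/2\subset K_\bq$, we have $U_{j+1}\cup2U_{j+1}\subset U_j$ and $[0,1]^N\cap\bigcap U_j\subset W(n,m;\ck)$. We verify the remaining hypothesis of Lemma \ref{l:full} with $r_j=2C/j$, where $C$ is the constant of Proposition \ref{p:key}.

Fix $j$. For each $\bv$, apply Proposition \ref{p:key} to the targets $2^{-j}K_{q\bv}$ and the density $r\mapsto\omega_j(r/|\bv|_2)$. The corresponding numbers $V_q$ and $L_q(\lambda)$ are at least $V_{q\bv}$ and $L_{q\bv}(\lambda)$ multiplied by $2^{-jm}/\omega(r_j)$. By Lemma \ref{l:directions}, the series $\fs$ formed with the directions of the proposition have infinite sum over $\bv$. This remains true after removing the finitely many $\bq$ with $|\bq|<j$ and keeping a suitable one of each pair $\pm\bv$.

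We can therefore choose finitely many pairwise non-parallel $\bv$, and finite sets $Q_\bv$ with $|\bv|\min Q_\bv\ge j$, whose series satisfy $\sum_\bv\fs_\bv\ge1$. Let $A_\bv\subset\R^m$ be the sets of heavy points given by the proposition. Then $\sum_\bv\vol(A_\bv)\gg1$. The variables $\bv\bx\bmod\Z^m$ are uniform and pairwise independent. So, by \eqref{eq:CS}, the set of $\bx$ with $\bv\bx\in A_\bv$ for some $\bv$ has measure $\gg1$.

In suitable orthonormal coordinates, $\bx\mapsto\bv\bx$ is a coordinate projection multiplied by $|\bv|_2$. Suppose that $\bv\bx\in A_\bv$ is heavy with radius $r$. By scaling and \eqref{eq:slice},
\[
\mathcal C_{\omega_j}\big(U_j\cap B(\bx,2r/|\bv|_2)\big)\gg(r/|\bv|_2)^N,\qquad2r/|\bv|_2\le r_j.
\]
The implied constants here and in the previous paragraph do not depend on $j$. Lemma \ref{l:full} now completes the proof of Theorem \ref{t:main}.

\section{The natural series and its limits}\label{s:cor}

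\begin{proof}[Proof of Corollary \ref{c:natural}]
By \eqref{eq:trivial}, $\Sigma(\ck,f)\le\sum V_\bq$. So assume that $\sum V_\bq=\infty$, with $f$ normalised. We must show that $\Sigma(\ck,f)=\infty$. For the first two items we use the bound $\Sigma(\ck,f)\gg\sum_{\bv,q}V_{q\bv}\varphi(q)/q$ from \eqref{eq:trivial}.

(1) The vectors with $q_1=h$ and $1\le q_2\le h$ form a positive proportion of those with $|\bq|=h$. The mean of $\varphi(\gcd\bq)/\gcd\bq$ over them is at least $\prod_{p\mid h}(1-p^{-2})\gg1$, and $V_\bq$ depends only on $h$.

(2) Since $f$ is non-decreasing, $V_{q\bv}/q^N$ is non-increasing in $q$. So for all $j\ge0$,
\[
\sum_{2^j\le q<2^{j+1}}V_{q\bv}\ll2^jV_{2^j\bv}\ll\sum_{2^{j-1}<q\le2^j}\frac{\varphi(q)}qV_{q\bv}.
\]

(3) Here $\omega(r)\gg1/r$ for $r\le1$, so $L_\bq\gg1$. Apply Lemma \ref{l:wide} to the numbers $\min\{1,V_{q\bv}\}$.

For the last two items, drop the index $\bq$ and choose $r$ with $\omega(r/|\bq|)\wid_\lambda(K^r)\le2L$, where $\lambda=\lambda_\bq$. Then $r\le L$ and $\wid_\lambda(K)\le2L$. Since $\vol(K^r)\ll(s_1+r)(s_2+r)$ and $\wid_\lambda(K^r)\ge|\lambda|_2(s_1+r)$, we get
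\[
V\ll L(s_2+L)/|\lambda|_2.
\]
If $s_2\le L$, then $L\gg V^{1/2}$, and Lemma \ref{l:wide} handles these $\bq$. So we may assume that $s_2/|\lambda|_2\gg V/L$ for all $\bq$.

(5) We have $L\gg s_2\dist(\lambda,\R\mathbf u)\gg(s_2/|\lambda|_2)^A\gg(V/L)^A$. Thus $L\gg V^{A/(A+1)}$, and Lemma \ref{l:wide} applies again.

(4) We have $V_{q\bv}/L_{q\bv}\ll z_q^{-2}$, where $z_q=\max\{2,(\log2q)^{c/2}\}$. In each cluster keep only the members $q=dk$ with $k\le z_q$. For these, $\sum V_{q\bv}/L_{q\bv}\ll\sum k^{-2}\ll1$. So those with $L_{q\bv}\le qt$ contribute $O(t)$ to $\sum V_{q\bv}/q$. It follows that
\[
\Sigma(\ck,f)\gg\sum_{\bv,q}V_{q\bv}\,\PP_q(k\le z_q).
\]
Let $y=z_q^\kappa$, with $\kappa>0$ a small absolute constant. The logarithm of the $y$-smooth part of $k$ has mean at most $\sum_{p\le y}(\log p)/(p-1)\le\frac12\log z_q$. So this part is at most $z_q$ with probability at least $1/2$. Independently, $k$ has no prime factor above $y$ with probability $\prod_{p\mid q,\,p>y}(1-1/p)$. This is $\gg_c1$ by Mertens' theorem, because the primes dividing $q$ and exceeding $\log2q$ have bounded reciprocal sum. Hence $\PP_q(k\le z_q)\gg_c1$.
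\end{proof}

The last proof is a variant of the construction of Duffin and Schaeffer \cite{DS}.

\begin{proof}[Proof of Proposition \ref{p:sharp}]
Let $j\ge3$, let $z$ be an integer that is large in terms of $j$, and put $y=z^{\exp(j)}$. Let $P$ be the product of the primes in $(z,y]$. Their reciprocal sum lies in $[j-1,j+1]$. Put
\[
Q_i=\{P/k:k\mid P,\ \nu(k)=i\},\qquad T_i=\sum_{q\in Q_i}q.
\]
Then $T_{z+1}\le(j+1)T_z/z$. Each $q\in Q_z$ satisfies $\sum_{p\mid q}1/p\ge j-2$, so $\varphi(q)/q\le\exp(2-j)$. Moreover $T_z\ge zq$, since for a fixed prime $p_0\mid P/q$ all the numbers $qp_0/p$ with $p\mid q$ lie in $Q_z$. For $q\in Q_z$, define
\[
\psi_1(q)=z^{1/2}q/T_z,\qquad\psi_2(q)=z^{-1/2}.
\]
Then $\psi_1\le\psi_2$ and $\sum_{Q_z}\psi_1\psi_2=1$. As $q>z$ and $\log2q\le2y$, we also have $\psi_2(q)\le(\log2q)^{-c(q)}$ for large $z$.

Consider the points of $[0,1]^2$ with $|qx_i-u_i|<\psi_i(q)$, $i=1,2$, for some $q\in Q_z$ and integers $u_1,u_2$. Those with $(u_1,q)=1$ form a set of measure at most $4\exp(2-j)$. For the others, $x_1$ is within $z^{1/2}/T_z$ of a fraction with denominator in $Q_{z+1}$. They form a set of measure at most $2z^{1/2}T_{z+1}/T_z\le2(j+1)z^{-1/2}$, which is less than $\exp(-j)$ for large $z$.

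Carry out this construction for $j=3,4,\dots$ with disjoint sets $Q_z$, and put $\psi_1=\psi_2=0$ elsewhere. Then $\sum\psi_1\psi_2=\infty$, while $W(1,2;\Psi)$ is null by the Borel--Cantelli lemma.
\end{proof}

\end{document}
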